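# Littlewood–Paley–Stein theory at $p=1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak type $(1,1)$ endpoint of Stein's multiplier theorem for arbitrary symmetric contraction semigroups. A multiplier of Laplace transform type is of weak type $(1,1)$ if its defining function satisfies a square-Dini condition, and no weaker modulus of continuity suffices. The best universal weak type constant of $L^{i\gamma}$ is comparable to $(1+|\gamma|)^{-1/2}e^{\pi|\gamma|/2}$. Without symmetry or positivity, we transfer the weak type bound for one-sided Calderón–Zygmund kernels to every Dunford–Schwartz operator or semigroup. We also prove the weak type $(1,1)$ variational ergodic theorem for these operators.

## 1. Introduction

Let $(X,\mu)$ be $\sigma$-finite and put $\|F\|_{1,\infty}=\sup_{\alpha>0}\alpha\,\mu\{|F|>\alpha\}$. A *Dunford–Schwartz (DS) operator* is a linear contraction of $L^1$ that also contracts the $L^\infty$ norm. A *DS semigroup* $P_t=e^{-tL}$ is a semigroup of DS operators that is strongly continuous on $L^2$. It is *symmetric* if $L$ is self-adjoint. Positivity is not assumed.

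Inequalities are stated for $f\in L^1\cap L^2$ and extend to $L^1$ by density. Constants $C$ depend only on their subscripts.

For bounded $a:(0,\infty)\to\mathbb C$, the associated multiplier of *Laplace transform type* is
$$\varphi_a(z)=z\int_0^\infty a(t)e^{-tz}\,dt\quad(z>0),\qquad \varphi_a(0)=0 .$$
The main example is $a(t)=t^{i\gamma}$, for which $\varphi_a(z)=\Gamma(1+i\gamma)z^{-i\gamma}$. Imaginary powers are taken to vanish on $\ker L$.

### Previous results

Arenas, Ciaurri and Labarga [1] bound $g$-functions, Laplace type multipliers and imaginary powers for the recurrence operator of the Jacobi polynomials on weighted $\ell^p$, $1<p<\infty$. Their model is Stein's theory [22], which bounds these operators on $L^p$, $1<p<\infty$, for every symmetric Markov semigroup. That theory was extended by transference in [10, 11], and the optimal angle of the $L^p$ functional calculus was found in [6].

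At $p=1$ the results have needed more structure.

* Imaginary powers are of weak type $(1,1)$ under doubling and heat kernel bounds [12, 21]. The same holds for particular semigroups, such as the Ornstein–Uhlenbeck semigroups [7, 13], with constants depending on the dimension.
* Weak type transference is known for measure-preserving actions and distributionally bounded representations [2, 5]. Dilation does not extend it to Markov operators, because conditional expectations are unbounded on $L^{1,\infty}$.
* In 2026, obstacle decompositions gave dimension-free endpoint bounds for Riesz transforms [20] and for Lévy multipliers [3]. The principles in [3] concern operators $DB^{-1}$, where $B$ is a generator and $D$ is local or dominated by $B$ on zero sets. An obstacle decomposition is also used for the $L^p$ calculus in [15].
* The closest result is due to B. Li, J. Li and J. Li [18]. They prove a universal weak type bound for the first-order Poisson $g$-function on complete Riemannian manifolds, and deduce one for a class of multipliers. Those multipliers tend to zero at $0$ and $\infty$, so imaginary powers are not included.

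### Results

Put $\omega_a(\delta)=\sup\{|a(t)-a(t')|:0<t\le t'\le(1+\delta)t\}$.

**Theorem A.** *For every symmetric DS semigroup,*
$$\|\varphi_a(L)f\|_{1,\infty}\le C\Big[\|a\|_\infty+\Big(\int_0^1\omega_a(\delta)^2\frac{d\delta}{\delta}\Big)^{1/2}\Big]\|f\|_1 \tag{1}$$
*and*
$$\|L^{i\gamma}f\|_{1,\infty}\le \frac{C}{|\Gamma(1+i\gamma)|}\|f\|_1,\qquad\gamma\in\mathbb R. \tag{2}$$

Recall that $|\Gamma(1+i\gamma)|^{-1}\asymp(1+|\gamma|)^{-1/2}e^{\pi|\gamma|/2}$. The next theorem shows that both estimates are sharp.

**Theorem B.**

1. *Let $\varphi:[0,\infty)\to\mathbb C$ with $\varphi(0)=0$. Suppose $\|\varphi(L)f\|_{1,\infty}\le W\|f\|_1$ for every finite birth–death chain with its reversible measure. Then $\varphi=\varphi_a$ with $\|a\|_\infty\le W$. In particular, the best universal constant for $L^{i\gamma}$ is at least $|\Gamma(1+i\gamma)|^{-1}$.*
2. *Let $\omega$ be continuous, concave and nondecreasing on $[0,\infty)$, with $\omega(0)=0$ and $\int_0^1\omega(\delta)^2\,d\delta/\delta=\infty$. There are $a\in C_c(0,\infty)$ with $\omega_a\le2\omega$ and a symmetric Markov semigroup for which $\varphi_a(L)$ is not of weak type $(1,1)$.*
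3. *For each $k\ge1$, the function $g_k(f)=(\int_0^\infty|t^k\partial_t^kP_tf|^2\,dt/t)^{1/2}$ fails to be of weak type $(1,1)$ for some symmetric Markov semigroup.*

The remaining results do not require symmetry.

**Theorem C (weak type transference).** *Let $B$ be a Banach space.*

1. *Let $k\in\ell^1(\mathbb Z;B)$ vanish for $n<0$. Suppose convolution with $k$ has norm at most $M$ from $\ell^2$ to $\ell^2(B)$, and $\sum_{n\ge j}\|k_{n+j}-k_n\|\le M$ for all $j\ge1$. Then for every DS operator $P$,*
$$\Big\|\sum_{n\ge0}k_nP^nf\Big\|_{L^{1,\infty}(B)}\le CM\|f\|_1.$$
2. *Let $k\in L^1(\mathbb R;B)$ vanish for $t<0$. Suppose convolution with $k$ has norm at most $M$ from $L^2(\mathbb R)$ to $L^2(\mathbb R;B)$, and $\int_s^\infty\|k(t+s)-k(t)\|\,dt\le M$ for all $s>0$. Then the same bound holds for $\int_0^\infty k(t)P_tf\,dt$, for every DS semigroup.*

The bounds do not depend on $\|k\|_1$. Write $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$.

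**Corollary D.** *Let $\pi/2<\theta<\pi$, and let $\varphi$ be a bounded holomorphic function on $\Sigma_\theta$ with values in a Hilbert space. For every DS semigroup,*
$$\|\varphi(L)f\|_{1,\infty}\le C_\theta\|\varphi\|_\infty\|f\|_1 .$$
*In particular, for $0<\sigma<1$ and $k\geq 1$, the $g_k$-function of $e^{-tL^\sigma}$ is of weak type $(1,1)$ with constant $C_{\sigma,k}$.*

By Theorem B, the angle $\pi/2$ cannot be lowered and $\sigma=1$ cannot be included.

For a sequence $w$ on an interval $J$ of integers, put
$$\|w\|_{V_q(J)}=\sup_J|w|+\sup_{N_0<N_1<\cdots}\Big(\sum_i|w(N_{i+1})-w(N_i)|^q\Big)^{1/q}.$$

**Theorem E.** *Let $P$ be a DS operator, $A_N=N^{-1}\sum_{0\le n<N}P^n$, and $q>2$. Then*
$$\big\|\,\|(A_Nf)_{N\ge1}\|_{V_q}\big\|_{1,\infty}\le C_q\|f\|_1 .$$

This strengthens the Dunford–Schwartz maximal and pointwise ergodic theorems. It was known for measure-preserving transformations [16], following Bourgain's $L^2$ inequality [4]. For DS operators, Le Merdy and Xu [17] proved the range $1<p<\infty$.

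To my knowledge, results A–E are new in this generality.

**Examples.** Theorem A holds with one absolute constant for the Laplacian on every complete Riemannian manifold, for every reversible Markov chain, and for the Ornstein–Uhlenbeck operator in any finite or infinite dimension.

In the setting of [1], let $J$ be the recurrence matrix of *any* system of orthonormal polynomials $p_n$ on $[-1,1]$, and let $v(n)=p_n(1)>0$. Since $Jv=v$, the operator $L=v^{-1}(I-J)v$ generates a symmetric Markov semigroup on $\ell^2(v^2)$. Hence, for $a$ satisfying the square-Dini condition,
$$\sum_{n:\ |\varphi_a(I-J)f(n)|>\alpha v(n)}v(n)^2\le \frac{C_a}{\alpha}\sum_n|f(n)|v(n).$$

### Classical facts used

The $L^2$ adjoint of a DS operator $P$ is a DS operator, and there is a positive DS operator $|P|$ with $|Pf|\le|P||f|$. We also use four $L^2$ estimates.

* **(F1)** $\|\sup_N|A_Ng|\|_2\le C\|g\|_2$. This is the Dunford–Schwartz maximal theorem.
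* **(F2)** The norm of $\sum_{n\ge0} k_nP^n:L^2\to L^2(B)$ is at most that of convolution with $k$ from $\ell^2$ to $\ell^2(B)$. See [10], and [17, §3] for the vector-valued argument.
* **(F3)** $\big\|\|(A_Ng)_N\|_{V_q}\big\|_2\le C_q\|g\|_2$ for $q>2$ [17, Theorem 3.1].
* **(F4)** For symmetric DS semigroups, $\|\sup_t|P_tg|\|_2\le C\|g\|_2$ [11, 22].

By Fatou's lemma, $L^{1,\infty}$ bounds pass to $L^2$ limits. We use this without further comment.

## 2. The decomposition

We use the filling scheme of Chacon and Ornstein [9], in a signed form going back to Chacon [8], in place of the Calderón–Zygmund decomposition.

**Lemma 1.** *Let $P$ be a linear contraction of $L^1$, $f\in L^1$ and $\lambda>0$. There are functions $e_j$, $j\ge0$, and a set $\Omega$ such that $E=\sum_j|e_j|$ satisfies*
$$E\le\lambda,\qquad\|E\|_1\le\|f\|_1,\qquad\mu(\Omega)\le\|f\|_1/\lambda,$$
*and, for all $n\ge0$,*
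$$P^nf=\sum_{j=0}^nP^{n-j}e_j\qquad\text{on }X\setminus\Omega. \tag{3}$$

*Proof.* Start with $f_0=f$ and define
$$e_n=\min\Big(|f_n|,\ \lambda-\sum_{j<n}|e_j|\Big)\operatorname{sgn}f_n,\qquad b_n=f_n-e_n,\qquad f_{n+1}=Pb_n .$$
Clearly $E\le\lambda$. Since $|f_n|=|e_n|+|b_n|$, we have $\|e_n\|_1+\|f_{n+1}\|_1\le\|f_n\|_1$. Summing gives $\|E\|_1\le\|f\|_1$.

Let $\Omega=\{E=\lambda\}$, so that $\mu(\Omega)\le\|f\|_1/\lambda$. If $b_n(x)\ne0$, then $\sum_{j\le n}|e_j(x)|=\lambda$. Thus every $b_n$ vanishes off $\Omega$. Finally, induction gives $P^nf=b_n+\sum_{j\le n}P^{n-j}e_j$. ∎

Formally $f=\sum e_j+(I-P)\sum b_j$, which is an obstacle decomposition. What matters here is to keep the individual $e_j$, that is, the time at which each portion of mass is deposited.

For a summable kernel $k$, put $K_j=\sum_{n\ge0}k_{n+j}P^n$. Then (3) gives
$$K_0f=\sum_{j\ge0}K_je_j\qquad\text{on }X\setminus\Omega, \tag{4}$$
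with absolute convergence in $L^1$.

When $P$ is a DS operator, set $A_0=I$ and define the *good function*
$$G=\sum_{j\ge0}A_je_j\in L^1 .$$
For $g\in L^1\cap L^\infty$ we have $|\langle G,g\rangle|\le\int E\,\sup_j|A_j^*g|\,d\mu$. Applying (F1) to $P^*$ gives
$$\|G\|_2^2\le C\|E\|_2^2\le C\lambda\|f\|_1. \tag{5}$$

We write $\kappa_N=N^{-1}\mathbf 1_{[0,N)}$ for the kernel of $A_N$.

## 3. Weak type transference

**Proof of Theorem C(1).** By (4),
$$K_0f=K_0G+\sum_{j\ge1}(K_j-K_0A_j)e_j\qquad\text{on }X\setminus\Omega. \tag{6}$$
Here $K_j-K_0A_j=\sum_{n\ge0}d_j(n)P^n$, where $d_j(n)=k_{n+j}-(k*\kappa_j)(n)$. We claim that
$$\sum_{n\ge0}\|d_j(n)\|\le6M. \tag{7}$$

For $n\ge3j$, the vector $d_j(n)$ is the average of $k_{n+j}-k_{n-i}$ over $0\le i<j$, and $n-i\ge i+j$. By the smoothness hypothesis, these $n$ contribute at most $M$.

For $n<3j$ we estimate the two terms of $d_j$ separately. Cauchy–Schwarz and the $\ell^2$ bound give
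$$\sum_{0\le n<3j}\|(k*\kappa_j)(n)\|\le\sqrt{3j}\,M\|\kappa_j\|_2=\sqrt3M.$$
For the other term, compare $k_m$ with $j^{-1}\sum_{i=1}^jk_{m+i}$ for $j\le m<4j$. The norms of the differences sum to at most $M$. The norms of the averages sum to at most $\sqrt3M$, as above. The total is at most $(2+2\sqrt3)M$, which proves (7).

The sum in (6) therefore has $L^1(B)$ norm at most $6M\|f\|_1$. Using (F2), (5) and Chebyshev's inequality,
$$\mu\{\|K_0f\|>2\alpha\}\le\Big(\frac1\lambda+\frac{CM^2\lambda}{\alpha^2}+\frac{6M}{\alpha}\Big)\|f\|_1 .$$
Take $\lambda=\alpha/M$. ∎

**Proof of Theorem C(2).** Let $\Lambda(x)=(1-|x|)_+$. For $\tau>0$ put
$$k^\tau_n=\int k(t)\Lambda(t/\tau-n-1)\,dt.$$
Up to a shift, convolution with $k^\tau$ is the compression of convolution with $k$ to step functions of mesh $\tau$. Its norm is therefore at most $M$.

The only term with negative index is $k^\tau_{-1}$, and it tends to $0$ as $\tau\to0$. We delete it. Since $\sum_{n\ge j}\Lambda(t/\tau-n-1)\le\mathbf 1_{t>j\tau}$, we also have $\sum_{n\ge j}\|k^\tau_{n+j}-k^\tau_n\|\le M$.

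Part (1) now applies to $P_\tau$ with constant $M+o(1)$. By dominated convergence, $\sum_{n\ge0} k_n^\tau P_{n\tau}f\to\int k(t)P_tf\,dt$ in $L^2(B)$. ∎

**Proof of Corollary D.** Put $\varphi^\varepsilon(z)=\varphi(z)\,z(z+\varepsilon)^{-1}(1+\varepsilon z)^{-1}$. As usual [14], $\varphi(L)$ is the strong $L^2$ limit of $\varphi^\varepsilon(L)$ as $\varepsilon\to0$. It vanishes on $\ker L$.

Fix $\nu\in(\pi/2,\theta)$. Then $\varphi^\varepsilon(L)=\int_0^\infty k(t)P_t\,dt$, where
$$k(t)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}e^{tz}\varphi^\varepsilon(z)\,dz$$
and the contour is oriented upwards. The kernel $k$ is integrable and has Laplace transform $\varphi^\varepsilon$. Uniformly in $\varepsilon$,
$$\|\widehat k(\xi)\|=\|\varphi^\varepsilon(i\xi)\|\le C_\theta\|\varphi\|_\infty,\qquad\|k'(t)\|\le C_\theta\|\varphi\|_\infty t^{-2}.$$
With Plancherel's theorem, these bounds give both hypotheses of Theorem C(2).

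For the $g_k$-functions, take $\varphi(z)=\big((tz^\sigma)^ke^{-tz^\sigma}\big)_{t>0}\in L^2(dt/t)$ and $\pi/2<\theta<\min(\pi,\pi/(2\sigma))$. ∎

## 4. Proof of Theorem E

The kernels $\kappa_N$ are too rough for Theorem C, so we return to (6). Off $\Omega$,
$$A_Nf-A_NG=\sum_{j\ge1}\sum_{n\ge0}d_j(N,n)P^ne_j,\qquad d_j(N,n)=\kappa_N(n+j)-(\kappa_N*\kappa_j)(n).$$
Put $r_j(m)=\min(1,(m+1)_+/j)$ and $\beta_j(m)=\mathbf 1_{m\ge-j}-r_j(m)$. Then $\beta_j$ is supported in $[-j,j]$, takes values in $[0,1]$, and has total variation $2$. Since $N(\kappa_N*\kappa_j)(n)=r_j(n)-r_j(n-N)$,
$$d_j(N,n)=\frac{1-r_j(n)}N-\frac{\beta_j(n-N)}N\qquad(n\ge0).$$

For $2^i\le j<2^{i+1}$, write $d_j=d_j'-d_j''$, where
$$d_j'=\mathbf 1_{N<2^{i+3}}\,d_j+\mathbf 1_{N\ge2^{i+3}}\frac{1-r_j(n)}N,\qquad d_j''=\mathbf 1_{N\ge2^{i+3}}\frac{\beta_j(n-N)}{N}.$$
Let $U(N)$ and $W(N)$ be the corresponding sums. Then $A_Nf=A_NG+U(N)-W(N)$ off $\Omega$.

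**The term $U$.** The coefficient $d_j'(N,n)$ vanishes for $n\ge9j$. As functions of $N$, both $\kappa_N(n+j)$ and $(\kappa_N*\kappa_j)(n)$ are unimodal with values in $[0,1/j]$. Indeed, the latter is $1/j$ times the Cesàro mean of the indicator of an interval. Hence $\|d_j'(\cdot,n)\|_{V_1}\le C/j$, and
$$\big\|\|U\|_{V_1}\big\|_1\le C\sum_j\|e_j\|_1\le C\|f\|_1. \tag{8}$$

**The term $W$.** For any partition of an interval $I$ into intervals $J$,
$$\|w\|_{V_2(I)}^2\le C\sum_J\|w\|^2_{V_2(J)}. \tag{9}$$
To see this, bound each increment joining two different intervals by the two suprema. Each $J$ is used in this way at most twice.

Let $W_i$ be the part of $W$ with $2^i\le j<2^{i+1}$, and let $E_i=\sum_{2^i\le j<2^{i+1}}|e_j|$. On $I_l=[2^l,2^{l+1})$, the sequence $W_i$ vanishes unless $l\ge i+3$. In that case, split $I_l$ into $2^{l-i}$ intervals $J$ of length $2^i$. The properties of $\beta_j$ give
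$$\|W_i\|_{V_1(J)}\le C2^{-l}\sum_{n:\ \operatorname{dist}(n,J)\le2^{i+1}}|P|^nE_i .$$
The right side has $L^2$ norm at most $C2^{i-l}\|E_i\|_2$. By (9),
$$\big\|\|W_i\|_{V_2(I_l)}\big\|_2\le C2^{(i-l)/2}\|E_i\|_2 .$$
Using (9) again, then Young's inequality and $E_i\ge0$, we obtain
$$\big\|\|W\|_{V_2}\big\|_2^2\le C\sum_l\Big(\sum_{i\le l}2^{(i-l)/2}\|E_i\|_2\Big)^2\le C\sum_i\|E_i\|_2^2\le C\|E\|_2^2\le C\lambda\|f\|_1. \tag{10}$$

Finally, (F3) and (5) bound the squared $L^2(V_q)$ norm of $(A_NG)_N$ by $C_q\lambda\|f\|_1$. Together with (8), (10) and the bound for $\mu(\Omega)$, Chebyshev's inequality gives
$$\mu\{\|(A_Nf)_N\|_{V_q}>3\lambda\}\le C_q\|f\|_1/\lambda .\qquad∎$$

## 5. Proof of Theorem A

To obtain sharp results we use (4) in a second way. It reduces the weak type bound to an $L^2$ maximal inequality for the translates of the kernel. Suprema over $s>0$ may be taken over rational $s$.

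**Lemma 2.** *Let $P_t$ be a DS semigroup, $k\in C_c([0,\infty))$, and $T_s=\int_0^\infty k(s+t)P_t\,dt$. If $\|\sup_{s>0}|T_s^*g|\|_2\le S\|g\|_2$ for all $g$, then*
$$\|T_0f\|_{1,\infty}\le2S\|f\|_1.$$

*Proof.* We first prove the discrete analogue. Suppose the operators in (4) satisfy $\|\sup_j|K_j^*g|\|_2\le S\|g\|_2$. By duality,
$$\Big\|\sum_jK_je_j\Big\|_2^2\le S^2\|E\|_2^2\le S^2\lambda\|f\|_1.$$
Thus $\mu\{|K_0f|>\alpha\}\le(\lambda^{-1}+S^2\lambda\alpha^{-2})\|f\|_1$. The choice $\lambda=\alpha/S$ gives the constant $2S$.

For the continuous case, let $\tau\in(0,1]$ be rational. Form the operators $K_j$ from the DS operator $Q=(I+\tau L)^{-1}$ and the kernel $k_n=\tau k(n\tau)$. If $N_u$ is a Poisson random variable of mean $u$, then
$$Q^n=\tau^{-1}\int_0^\infty\mathbb P(N_{t/\tau}=n-1)P_t\,dt\qquad(n\ge1).$$
Consequently
$$K_j=\tau k(j\tau)I+\int_0^\infty\mathbb E\,k(j\tau+\tau+\tau N_{t/\tau})\,P_t\,dt .$$
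It follows that
$$\sup_j|(K_j-T_{j\tau})^*g|\le\tau\|k\|_\infty|g|+\int_0^\infty\varepsilon_\tau(t)|P_t^*g|\,dt,$$
where $\varepsilon_\tau(t)=\sup_{s\ge0}|\mathbb E\,k(s+\tau+\tau N_{t/\tau})-k(s+t)|$.

By uniform continuity of $k$, the bounded functions $\varepsilon_\tau$ tend to zero pointwise as $\tau\to0$. If $k$ is supported in $[0,t_0]$, then for $t>t_0$,
$$\varepsilon_\tau(t)\le\|k\|_\infty e^{t_0}\,\mathbb Ee^{-\tau N_{t/\tau}}\le\|k\|_\infty e^{t_0-t/2}.$$
So $\int\varepsilon_\tau\to0$. By continuity, the hypothesis also covers $s=0$. The discrete estimate therefore applies with $S+o(1)$, and $K_0\to T_0$ in operator norm. ∎

Now assume $L$ is self-adjoint. For bounded continuous $a$, let $a_s=a(s+\cdot)$, and let $S(a)$ be the best constant in
$$\Big\|\sup_{s>0}\big|(\varphi_{a_s}(L)-a(s))g\big|\Big\|_2\le S(a)\|g\|_2 .$$
If $a\in C_c^1(0,\infty)$, integration by parts gives
$$\varphi_{a_s}(L)-a(s)=\int_0^\infty a'(s+t)P_t\,dt.$$
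Taking adjoints replaces $a$ by $\bar a$. Lemma 2 thus yields
$$\|\varphi_a(L)f\|_{1,\infty}\le2S(\bar a)\|f\|_1,\qquad a\in C_c^1(0,\infty). \tag{11}$$

Fix $\eta\in C_c^\infty(\mathbb R)$ with $0\le\eta\le1$ and $\eta(0)=1$. For $R\ge1$ put $\eta_R(t)=\eta(R^{-1}\log t)$.

### Proof of (1)

Define
$$D_s(t)=\begin{cases}a(t+s)-a(s),&t<s,\\ a(t+s)-a(t-s),&t>s.\end{cases}$$
Comparing symbols gives the identity
$$\varphi_{a_s}(L)=a(s)(I-P_s)+P_s\varphi_a(L)+\int_0^\infty D_s(t)\,tLP_t\,\frac{dt}t .$$
Since $|\varphi_a|\le\|a\|_\infty$, (F4) bounds the maximal functions of the first two terms in $L^2$ by $C\|a\|_\infty\|g\|_2$. The third term, applied to $g$, is pointwise at most
$$\|D_s\|_{L^2(dt/t)}\Big(\int_0^\infty|tLP_tg|^2\frac{dt}{t}\Big)^{1/2}.$$
By the spectral theorem, the last factor has $L^2$ norm at most $\|g\|_2/2$.

We have $|D_s(t)|\le\omega_a(t/s)$ for $t<s$, and $|D_s(t)|\le\omega_a(3s/t)$ for $t\ge3s$. In between, $|D_s|\le2\|a\|_\infty$. Therefore
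$$S(a)\le C\Big[\|a\|_\infty+\Big(\int_0^1\omega_a(\delta)^2\frac{d\delta}\delta\Big)^{1/2}\Big]. \tag{12}$$
With (11), this proves (1) for $a\in C_c^1(0,\infty)$.

For general $a$, mollify in the variable $\log t$ and multiply by $\eta_R$. This does not increase $\|a\|_\infty$, and it increases $\omega_a(\delta)$ by at most $C\|a\|_\infty\delta$. The resulting symbols converge boundedly and pointwise to $\varphi_a$. Hence the operators converge strongly on $L^2$, and (1) follows. ∎

### Proof of (2)

It suffices to prove
$$\sup_{\gamma\in\mathbb R}S(t^{i\gamma})\le C. \tag{13}$$
Indeed, Fourier inversion gives $t^{i\gamma}\eta_R(t)=\int\widehat\eta(\xi)\,t^{i(\gamma+\xi/R)}d\xi$, with a suitable normalization of $\widehat\eta$. By (13) and Minkowski's inequality, $S(t^{i\gamma}\eta_R)\le C\|\widehat\eta\|_1$. Apply (11) and let $R\to\infty$. This shows that $\Gamma(1+i\gamma)L^{-i\gamma}$ has weak type constant at most $C$, which is (2).

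For $|\gamma|\le1$, (13) follows from (12). Let $|\gamma|\ge1$ and $a(t)=t^{i\gamma}$. Then $\varphi_{a_s}(z)=s^{i\gamma}F(sz)$, where
$$F(z)=z\int_0^\infty(1+t)^{i\gamma}e^{-tz}dt .$$
Put $\rho(0)=0$ and
$$\rho(z)=F(z)-(1-e^{-z/|\gamma|})-\Gamma(1+i\gamma)z^{-i\gamma}e^{-z}.$$
Then
$$\varphi_{a_s}(L)-a(s)=-s^{i\gamma}P_{s/|\gamma|}+P_s\varphi_a(L)+s^{i\gamma}\rho(sL).$$
The first two terms are controlled by (F4). For the third, the Sobolev inequality in the variable $\log s$ and the spectral theorem give
$$\Big\|\sup_s|\rho(sL)g|\Big\|_2^2\le\|g\|_2^2\int_0^\infty\big(|\rho(z)|^2+|z\rho'(z)|^2\big)\frac{dz}z. \tag{14}$$
We bound this integral uniformly in $\gamma$, using $|\gamma\,\Gamma(1+i\gamma)|\le C$.

For $z\le1$, the formula
$$F(z)=e^z\Big(\Gamma(1+i\gamma)z^{-i\gamma}-z\int_0^1t^{i\gamma}e^{-tz}dt\Big)$$
shows that $|\rho(z)|+|z\rho'(z)|\le Cz$.

For $z\ge1$, both $F(z)$ and $zF'(z)$ have the form
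$$I_\psi(z)=z\int_0^\infty(1+t)^{i\gamma}\psi(tz)\,dt,$$
with $\psi(u)=e^{-u}$ and $\psi(u)=(1-u)e^{-u}$ respectively. These two functions have integrals $1$ and $0$. Integration by parts gives
$$|I_\psi(z)|\le\frac z{|\gamma|}\Big(|\psi(0)|+\int_0^\infty(1+u/z)|\psi'(u)|\,du\Big)\le\frac{Cz}{|\gamma|}.$$
The inequality $|(1+t)^{i\gamma}-1|\le|\gamma|t$ gives $|I_\psi(z)-\int_0^\infty\psi|\le C|\gamma|/z$. Hence
$$|\rho(z)|+|z\rho'(z)|\le C\min(z/|\gamma|,\,|\gamma|/z)+Cze^{-z}\qquad(z\ge1).$$
The integral in (14) is thus bounded by an absolute constant, which proves (13). ∎

## 6. Proof of Theorem B

Weak type constants are unchanged when the measure is multiplied by a scalar. So if they are unbounded along a sequence of finite reversible chains, the direct sum of those chains is a single counterexample on a probability space. It therefore suffices to work with finite chains.

### Part 1

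Fix distinct $z_1,\dots,z_n>0$ and $\varepsilon\in(0,1)$. Choose a probability measure with support $\{0,z_1,\dots,z_n\}$ and mass $1-\varepsilon$ at $0$. The recurrence for its orthonormal polynomials gives a symmetric tridiagonal matrix $H$, indexed by $\{0,\dots,n\}$, with this spectral measure at the vertex $n$. After conjugating by signs, we may assume that the entries adjacent to the diagonal are negative.

By the Perron–Frobenius theorem, $H$ has a positive unit null vector $v$, and $v_n^2=1-\varepsilon$. Then $L=v^{-1}Hv$ generates a birth–death chain with reversible measure $\mu=v^2$.

We use square brackets for divided differences. Since $(H^k)_{n0}=0$ for $k<n$, polynomial interpolation on the spectrum gives, for every function $\psi$,
$$\psi(H)_{n0}=\psi[0,z_1,\dots,z_n]\,(H^n)_{n0}.$$
Taking $\psi=\mathbf 1_{\{0\}}$ shows that $(H^n)_{n0}=(-1)^nz_1\cdots z_n\,v_0v_n$.

Let $r(z)=\varphi(z)/z$ and $f=\mathbf 1_{\{0\}}/\mu(0)$. Then $\|f\|_1=1$ and
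$$\varphi(L)f(n)=\frac{\varphi(H)_{n0}}{v_0v_n}=(-1)^nz_1\cdots z_n\,r[z_1,\dots,z_n].$$
The hypothesis gives $(1-\varepsilon)|\varphi(L)f(n)|\le W$. Letting $\varepsilon\to0$,
$$z_1\cdots z_n\,|r[z_1,\dots,z_n]|\le W.$$

The divided differences of $r$ of every order are thus locally bounded, so $r\in C^\infty(0,\infty)$. Letting the points coalesce gives
$$z^{k+1}|r^{(k)}(z)|\le W\,k!\qquad(k\ge0,\ z>0).$$
Widder's theorem [23, Ch. VII, §16] states that these inequalities hold exactly when $r$ is the Laplace transform of a function $a$ with $\|a\|_\infty\le W$.

For $\varphi(z)=z^{i\gamma}$, uniqueness of Laplace transforms forces $a(t)=t^{-i\gamma}/\Gamma(1-i\gamma)$. This gives the stated lower bound. ∎

### Part 3

For $\psi\in C_c^\infty(0,\infty)$, put $a=(t^{k-1}\psi)^{(k-1)}$. Integration by parts gives $\varphi_a(z)=\int_0^\infty\psi(t)(tz)^ke^{-tz}\,dt/t$. Hence
$$|\varphi_a(L)f|\le\|\psi\|_{L^2(dt/t)}\,g_k(f).$$
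If $g_k$ had a weak type bound $W$ on all finite chains, Part 1 would give $\|(t^{k-1}\psi)^{(k-1)}\|_\infty\le W\|\psi\|_{L^2(dt/t)}$ for all $\psi$. This fails for narrow bumps. ∎

### Part 2

Artificial time delays also occur in Ornstein's counterexample to the maximal inequality for powers of a self-adjoint operator [19]. Here they let different points see different translates of $a$.

**Lemma 3.** *Let $a\in C_c(0,\infty)$, and suppose $\varphi_a(L)$ has weak type constant at most $W$ for all finite reversible chains. Let $L_0$ generate a reversible chain on a finite probability space $(Y,\nu)$, and let $s:Y\to(0,\infty)$. Then*
$$\Big\|\sum_{y\in Y}\big(\varphi_{a_{s(y)}}(L_0)-a(s(y))\big)\mathbf 1_{\{y\}}\Big\|_{L^{1,\infty}(\nu)}\le W. \tag{15}$$

*Proof.* Attach to each $y=(y,0)$ a path $(y,1),\dots,(y,n)$, and set $\mu(y,i)=\varepsilon^i\nu(y)$. Let the chain jump from $(y,i)$ to $(y,i-1)$ at rate $n/s(y)$, and back at rate $\varepsilon n/s(y)$. Keep the original rates on $Y$. The new chain is reversible with respect to $\mu$. Call its generator $L$.

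The function $f=\varepsilon^{-n}\mathbf 1_{\{i=n\}}$ has $L^1$ norm one. For $x\in Y$, reversibility gives, in terms of matrix entries,
$$\nu(x)\,\varphi_a(L)f(x)=-\sum_y\nu(y)\int_0^\infty a(t)\,\partial_t\,e^{-tL}\big((y,n),x\big)\,dt. \tag{16}$$
Since $a$ has compact support, the right side is continuous in the rates. We may therefore let $\varepsilon\to0$.

In the limit, the chain started at $(y,n)$ enters $Y$ at $y$ and then follows $L_0$. Its entrance time $\tau_y$ has a gamma distribution with mean $s(y)$ and variance $s(y)^2/n$. The transition probability in (16) becomes $\mathbb E[\mathbf 1_{\tau_y\le t}\,e^{-(t-\tau_y)L_0}(y,x)]$. So (16) tends to
$$\sum_y\nu(y)\,\mathbb E\big[\varphi_{a_{\tau_y}}(L_0)-a(\tau_y)I\big](y,x).$$
Now let $n\to\infty$, divide by $\nu(x)$, and use the reversibility of $L_0$. The function in (15) is thus a pointwise limit on $Y$ of functions with weak norm at most $W$. ∎

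**Construction of $a$.** Fix a large integer $m\ge9$. Put $\ell_k=m^{-k}$ and $\omega_k=\omega(\ell_k)$. The hypothesis on $\omega$ gives $\sum_k\omega_k^2=\infty$.

Consider the Cantor set of points
$$s(y)=1+4\sum_{k\ge1}y_k\ell_k,\qquad y_k\in\{0,1\}.$$
Its intervals of generation $k$ have length $4\ell_k/(m-1)$. In each interval of generation $k-1$, with left endpoint $u$, place a tent function of height $\omega_k$ on $[u+\ell_k,u+3\ell_k]$. This tent lies in the gap between the two children of the interval. Let $a$ be the sum of all the tents, over $k\geq1$.

The tents have disjoint supports in $[1,2]$, and $a$ vanishes on the Cantor set. By concavity, each tent has modulus of continuity at most $\omega$. Since $a$ is also their supremum,
$$|a(t)-a(t')|\le\omega(|t-t'|).$$
In particular $a\in C_c(0,\infty)$ and $\omega_a\le2\omega$.

We claim that, uniformly in $y$ and $k$,
$$u_k(y):=\varphi_{a_{s(y)}}(1/\ell_k)=\int_0^\infty a(s(y)+\ell_kt)e^{-t}dt=\omega_k\big(c\,\mathbf 1_{y_k=0}+O(1/m)\big), \tag{17}$$
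where $c=\int_1^3(1-|t-2|)e^{-t}dt>0$. Let $I$ be the interval of generation $k-1$ containing $s(y)$. There are three contributions.

* The central tent of $I$ contributes $\omega_k(c+O(1/m))$ if $y_k=0$. If $y_k=1$, it lies to the left of $s(y)$ and contributes nothing.
* The other tents in $I$ have height at most $\omega_k$ and lie in a set of length $O(\ell_k/m)$. They contribute $O(\omega_k/m)$.
* The function $a$ vanishes for a distance $\ell_{k-1}/2$ to the right of $I$. Also $a(s(y)+\ell_kt)\le\omega(\ell_kt)\le t\omega_k$ for $t\ge1$. So the remaining tents contribute at most $\omega_k\int_{m/2}^\infty te^{-t}dt$.

This proves (17).

**The chain.** Let $Y=\{0,1\}^N$ with the uniform measure, and set $y_k=0$ for $k>N$. Let $\mathbb E_k$ be conditional expectation given the first $k$ coordinates, and let $\Delta_k=\mathbb E_k-\mathbb E_{k-1}$. With $z_0=0$ and $z_k=1/\ell_k$ for $k\geq1$, the operator
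$$L_0=\sum_{k=1}^Nz_k\Delta_k=\sum_{k=1}^N(z_k-z_{k-1})(I-\mathbb E_{k-1})$$
generates a reversible Markov chain.

Since $a(s(y))=0$, the function in (15) is
$$Z=\sum_{k=1}^N\Delta_ku_k .$$
This is a sum of martingale differences. For $m$ large, (17) gives $c\,\omega_k/4\le|\Delta_ku_k|\le c\,\omega_k$ everywhere.

Put $V=(\sum_{k\le N}\omega_k^2)^{1/2}$. Orthogonality gives $\|Z\|_2\ge cV/4$, and Burkholder's square function inequality gives $\|Z\|_4\le CV$. The Paley–Zygmund inequality then yields $\|Z\|_{1,\infty}\ge V/C$.

Since $V\to\infty$ as $N\to\infty$, no finite $W$ can satisfy (15). ∎

## References

1. A. Arenas, Ó. Ciaurri, E. Labarga, *Discrete harmonic analysis associated with Jacobi expansions III*, arXiv:1906.07999.
2. N. Asmar, E. Berkson, T. A. Gillespie, *Transference of weak type maximal inequalities by distributionally bounded representations*, Quart. J. Math. 43 (1992).
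3. R. Bañuelos, M. Hormozi, A. Volberg, *The Brézis–Strauss decomposition and its applications*, arXiv:2612.06870.
4. J. Bourgain, *Pointwise ergodic theorems for arithmetic sets*, Publ. Math. IHÉS 69 (1989).
5. A. P. Calderón, *Ergodic theory and translation-invariant operators*, Proc. Nat. Acad. Sci. USA 59 (1968).
6. A. Carbonaro, O. Dragičević, *Functional calculus for generators of symmetric contraction semigroups*, Duke Math. J. 166 (2017).
7. V. Casarino, P. Ciatti, P. Sjögren, *Spectral multipliers in a general Gaussian setting*, arXiv:2202.01547.
8. R. V. Chacon, *On the ergodic theorem without assumption of positivity*, Bull. Amer. Math. Soc. 67 (1961).
9. R. V. Chacon, D. S. Ornstein, *A general ergodic theorem*, Illinois J. Math. 4 (1960).
10. R. Coifman, R. Rochberg, G. Weiss, *Applications of transference: the $L^p$ version of von Neumann's inequality and the Littlewood–Paley–Stein theory*, in Linear Spaces and Approximation, Birkhäuser, 1978.
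11. M. Cowling, *Harmonic analysis on semigroups*, Ann. of Math. 117 (1983).
12. X. T. Duong, D. W. Robinson, *Semigroup kernels, Poisson bounds, and holomorphic functional calculus*, J. Funct. Anal. 142 (1996).
13. J. García-Cuerva, G. Mauceri, P. Sjögren, J. L. Torrea, *Spectral multipliers for the Ornstein–Uhlenbeck semigroup*, J. Anal. Math. 78 (1999).
14. M. Haase, *The Functional Calculus for Sectorial Operators*, Birkhäuser, 2006.
15. D. He, *Holomorphic calculus on $L^p(\ell^q)$ with optimal angle*, arXiv:2611.07430.
16. R. Jones, R. Kaufman, J. Rosenblatt, M. Wierdl, *Oscillation in ergodic theory*, Ergodic Theory Dynam. Systems 18 (1998).
17. C. Le Merdy, Q. Xu, *Strong $q$-variation inequalities for analytic semigroups*, arXiv:1103.2874.
18. Bo Li, Ji Li, Jinxia Li, *A geometry-independent endpoint estimate for the Littlewood–Paley $g$-function generated by the Poisson semigroup*, arXiv:2610.21847.
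19. D. S. Ornstein, *On the pointwise behavior of iterates of a self-adjoint operator*, J. Math. Mech. 18 (1968/69).
20. Y. Ouyang, D. Spector, C. B. Stockdale, *A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\mathbb R^n$*, arXiv:2608.18068.
21. A. Sikora, J. Wright, *Imaginary powers of Laplace operators*, Proc. Amer. Math. Soc. 129 (2001).
22. E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton, 1970.
23. D. V. Widder, *The Laplace Transform*, Princeton, 1941.
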